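\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\q}{\mathbb{Q}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\Kt}{\widetilde{K}}
\newcommand{\Ft}{\widetilde{F}}
\newcommand{\Kc}{K^{cyc}}
\newcommand{\G}{\operatorname{Gal}}
\newcommand{\g}{\mathcal{G}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\om}{\Omega}
\newcommand{\la}{\Lambda}
\newcommand{\hm}{\operatorname{Hom}}
\newcommand{\fl}{\mathfrak{l}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{con}{Conjecture}

\begin{document}

\title{Greenberg's Conjecture and Heights in Cyclotomic Towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R23; Secondary 11R18, 11R70}

\begin{abstract}
Greenberg's pseudo-null conjecture predicts that the annihilator of an unramified Iwasawa module has height at least 2. For an irregular prime $p$ satisfying Vandiver's conjecture, we show that this height grows in proportion to the degree along the tower $\q(\zeta_{p^n})$. The lower bound is explicit, and passes to all finite $p$-extensions unramified outside $p$. In particular, for odd $p<2^{31}$, Greenberg's conjecture holds for every such extension of $\q(\zeta_p)$.
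\end{abstract}

\maketitle

\section{Greenberg's conjecture}
Iwasawa theory collects the class groups in a tower of number fields into one module over a power series ring. Greenberg has conjectured that for the largest natural abelian tower, the support of this module has codimension at least 2. In this section we recall the conjecture and what is known for cyclotomic fields, and we state a result showing that for these fields the codimension is far larger.

Fix an odd prime $p$. For a number field $F$, let $A(F)$ be the $p$-part of its class group and $\Ft$ the compositum of its $\zp$-extensions. Then $\Gamma=\G(\Ft/F)\simeq\zp^d$ for some $d$, and $\la=\zp[[\Gamma]]$ is a regular local ring of dimension $d+1$. The Galois group $X$ of the maximal unramified abelian pro-$p$-extension of $\Ft$ is a finitely generated torsion $\la$-module \cite{Gr73}. We put
\[h(F)=\text{the height of }\operatorname{Ann}_\la(X)=d+1-\dim X,\]
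where $\dim$ is Krull dimension, and $h(F)=\infty$ if $X=0$.

\begin{con}[\cite{Gr01}, Conjecture 3.5]
For every number field $F$ the module $X$ is pseudo-null, that is, $h(F)\geq 2$.
\end{con}

Let $K_n=\q(\zeta_{p^n})$, $K=K_1$ and $\Kc=\bigcup_nK_n$. Write $i_p$ for the index of irregularity of $p$, and $\lambda_p$ for the Iwasawa invariant of $\Kc/K$. For regular $p$ all the modules $X$ considered below vanish, so we assume throughout that $p$ is irregular.

Building on work of McCallum \cite{Mc}, Marshall (\cite{Ma}, Theorem~1) proved that $h(K_n)\geq 2$ for all $n$ under three hypotheses: Vandiver's conjecture, the equality $\lambda_p=1$, and a bound on the $p$-torsion of the local units of $K$ modulo the closure of the global units. McCallum and Sharifi \cite{MS} then related Conjecture~1 to cup products of cyclotomic units. Under Vandiver's conjecture, Sharifi (\cite{Sh08}, Theorem~4.2 and Corollary~4.3) obtained
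\[h(K)\geq 1+\frac{\sigma}{i_p^2-i_p+1},\]
where $\sigma$ counts the eigenspaces of cyclotomic units on which these cup products are non-zero for all irregular indices at once. Computed values then gave Conjecture~1 for $K$ when $p<1000$. Further criteria for the conjecture are given in \cite{NQD}.

Our bound needs no knowledge of the cup products, and it grows with $n$. Let $\om$ be the maximal pro-$p$-extension of $K$ unramified outside $p$. Let $s_n$ be the $p$-rank of $A(K_n)$, and $e_n$ the largest $p$-rank of an eigenspace of $\Delta=\G(K/\q)$ on $A(K_n)$. In Section~4 we prove

\begin{thm}
Suppose $p$ satisfies Vandiver's conjecture. Then for every $n\geq1$ and every finite extension $F$ of $K_n$ in $\om$,
\[h(F)>\frac{p^{\,n-1/2}}{\sqrt6\,e_ns_n}\geq\frac{p^{\,n-1/2}}{\sqrt6\,\lambda_p^2}.\]
\end{thm}

Thus Marshall's first two hypotheses already give $h(K_n)>p^{n-1/2}/\sqrt6$. One always has $h(K_n)\leq\frac12[K_n:\q]+1$, so for fixed $p$ the theorem determines the order of growth:
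\[h(K_n)\asymp[K_n:\q].\]
For Conjecture~1 itself we obtain the following.

\begin{cor}
Suppose $p$ satisfies Vandiver's conjecture, and let $F$ be a finite extension of $K$ in $\om$. Greenberg's conjecture holds for $F$ in each of these cases:
\begin{enumerate}
\item $i_p\leq\sqrt{p/6}$;
\item $\lambda_p=i_p$ and $F\supset K_2$;
\item $F\supset K_n$, where $p^{2n-1}\geq 6\lambda_p^4$.
\end{enumerate}
If $p<2^{31}$, it holds unconditionally for every finite extension of $K$ in $\om$.
\end{cor}

We have not been able to remove Vandiver's conjecture from Theorem~1. Nor do we obtain the best conceivable dependence on $p$: when $\lambda_p=1$, our lower and upper bounds for $h(K_n)$ differ by a factor of order $\sqrt p$.

The paper is arranged as follows. Section~2 contains a going-up theorem for heights (Theorem~2) and reduces the problem to cup products (Lemma~1). In Section~3 we use an identity in $K_2(\q(z))$ to show that many cup products over $K$ are non-zero (Theorem~3). In Section~4 we carry this information up the cyclotomic tower and prove Theorem~1.

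\section{Auxiliary modules}
Let $F$ be a finite extension of $K$ in $\om$, and $L/F$ a Galois extension with group $\Gamma\simeq\zp^d$. Then $L\subset\om$. We use the following notation:
\vspace{.1in}

\begin{tabular}{lll}
$\g_F$ & & the Galois group of $\om/F$\\
$H^i(F,M)$ & & the continuous cohomology of $\g_F$ with values in $M$\\
$A'(F)$ & & the quotient of $A(F)$ by the classes of primes above $p$\\
$\Gamma_n$ & & the Galois group of $\Kt_n/K_n$\\
$d_n$ & & the rank of $\Gamma_n$, equal to $\frac12[K_n:\q]+1$
\end{tabular}
\vspace{.1in}

Fix a compatible system of roots of unity $\zeta_{p^n}$. It identifies $\mu_p$ with $\fp$ as a $\g_K$-module. We recall from \cite{NSW}, Chapters VIII and X, that $\g_F$ is a finitely presented pro-$p$-group of cohomological dimension at most 2. In particular $H^2$ is right exact. There is an injection
\begin{equation}\label{kummer}
A'(F)/p\hookrightarrow H^2(F,\mu_p)
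\end{equation}
which takes norms to corestrictions, and which is bijective if $F$ has one prime above $p$. Hence $H^2(K_n,\mu_p)\simeq A(K_n)/p$, and this group is non-zero.

Let $F'$ run over the finite subextensions of $L/F$, and set
\[Z(L)=H^2(F,\fp[[\Gamma]])\simeq\varprojlim_{F'}H^2(F',\fp).\]
This is a finitely generated $\fp[[\Gamma]]$-module. The isomorphism is Shapiro's lemma. It is linear up to the involution $\gamma\mapsto\gamma^{-1}$, which does not affect dimensions.

\begin{thm}
Suppose $\dim Z(\Kt_n)\leq d_n-h$ for an integer $h\leq d_n$. Then $h(F)\geq h$ for every finite extension $F$ of $K_n$ in $\om$.
\end{thm}

\textbf{Proof}: Put $R=\fp[[\Gamma_n]]$. Since $\g_{K_n}$ is pro-$p$, the module $\fp[\g_{K_n}/\g_F]$ has a filtration with trivial quotients. Therefore
\[H^2(F,R)\simeq H^2(K_n,\fp[\g_{K_n}/\g_F]\otimes R)\]
has a finite filtration whose graded pieces are quotients of $Z(\Kt_n)$, and so has dimension at most $d_n-h$. The group $\Gamma'=\G(F\Kt_n/F)$ is open in $\Gamma_n$, so $R$ is finite and free over $\fp[[\Gamma']]$. It follows that $\dim Z(F\Kt_n)\leq d_n-h$.

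Let $\Gamma=\G(\Ft/F)$ have rank $d$. By right exactness, $Z(F\Kt_n)$ is the quotient of $Z(\Ft)$ by $d-d_n$ elements of the maximal ideal of $\fp[[\Gamma]]$. Hence $\dim Z(\Ft)\leq d-h$. Put $X'=\varprojlim A'(F')$, with $F'\subset\Ft$. By \eqref{kummer} the module $X'/p$ embeds in $Z(\Ft)$, and so $\dim X'\leq d+1-h$.

The kernel of $X\rightarrow X'$ is generated by decomposition groups above $p$. It is therefore a quotient of $\bigoplus_{v\mid p}\zp[[\Gamma/\Gamma_v]]$, where $\Gamma_v\subset\Gamma$ is the decomposition group of the prime $v$ of $F$. The field $K_n$ has finite class number and a single prime above $p$, so the inertia group of that prime is open in $\Gamma_n$. Each $\Gamma_v$ thus has rank at least $d_n\geq h$, and the kernel also has dimension at most $d+1-h$. $\Box$

\medskip
For $u\in(\z/p^n\z)^\times$, let $x_n(u)\in H^1(K_n,\mu_p)$ be the Kummer class of $1-\zeta_{p^n}^u$. Let $V_n$ be the span of these classes. The idea behind the next lemma, that surjective cup products stop an Iwasawa module from growing, comes from \cite{MS}, Section~10, and \cite{Sh08}, Section~4, where a form of it is attributed to Greenberg.

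\begin{lem}
Let $k/\fp$ be a finite extension, and let $t_1,\dots,t_c\in V_n\otimes k$ be such that
\[V_n\otimes k\longrightarrow H^2(K_n,k)^c,\qquad x\mapsto(t_1\cup x,\dots,t_c\cup x)\]
is surjective. Then $c+1\leq d_n$ and $\dim Z(\Kt_n)\leq d_n-(c+1)$.
\end{lem}

\textbf{Proof}: Choose a basis $\gamma_0,\dots,\gamma_{d_n-1}$ of $\Gamma_n$ in which all elements but $\gamma_0$ fix $\Kc$. Write $k[[\G(\Kc/K_n)]]=k[[T]]$ with $\gamma_0=1+T$. Define $t_0\in\hm(\Gamma_n,k)$ by $t_0(\gamma_0)=1$ and $t_0(\gamma_i)=0$ for $i>0$.

Each $1-\zeta_{p^n}^u$ belongs to a norm compatible sequence of $p$-units in $\Kc$. This has two consequences. First, every $x\in V_n\otimes k$ lifts to $H^1(K_n,k[[T]])$, and in particular $t_0\cup x=0$. Second, the sequence defines an element of
\[\varprojlim_mH^1(K_m,\mu_{p^m})\simeq\varprojlim_mH^1(K_m,\z/p^m\z),\]
whose corestriction in $H^1(K_n,\zp)$ lifts $x_n(u)$. Hence $V_n\subset\hm(\Gamma_n,\fp)$. The hypothesis now shows that $t_0,t_1,\dots,t_c$ are linearly independent in $\hm(\Gamma_n,k)$, so $c+1\leq d_n$.

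Let $R=k[[T,y_1,\dots,y_c]]$, with maximal ideal $\mathfrak m$, and put $\mathfrak a=(y_1,\dots,y_c)$. By this independence, the map
\[k[[\Gamma_n]]\longrightarrow R,\qquad\gamma_i\mapsto 1+t_0(\gamma_i)T+\sum_{\nu=1}^ct_\nu(\gamma_i)y_\nu\]
is surjective. Its kernel is generated by $d_n-c-1$ elements, so it suffices to show that $H^2(K_n,R)$ is finite.

A minimal free resolution of $\fp$ over $\fp[[\g_{K_n}]]$ gives a complex
\[R\longrightarrow R^g\stackrel{\partial}{\longrightarrow}R^s\]
whose differentials vanish modulo $\mathfrak m$, and whose reduction modulo any ideal $J$ computes $H^*(K_n,R/J)$. Let $x\in V_n\otimes k\subset k^g$. By the first consequence above, $x$ has a lift $\tilde x\in R^g$ with $\partial\tilde x\in\mathfrak aR^s$. Modulo $(T)+\mathfrak a^2$, the group $\g_{K_n}$ acts on $R$ through $1+\sum t_\nu y_\nu$, and the resulting connecting map is cup product with the $t_\nu$. As $\mathfrak a\cap((T)+\mathfrak a^2)=\mathfrak{ma}$, we find
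\[\partial\tilde x\equiv\pm\sum_{\nu=1}^cy_\nu\,(t_\nu\cup x)\pmod{\mathfrak{ma}R^s}.\]
By the hypothesis and Nakayama's lemma, the image of $\partial$ contains $\mathfrak aR^s$. Therefore
\[H^2(K_n,R)=H^2(K_n,k[[T]])\simeq\Big(\varprojlim_mA(K_m)/p\Big)\otimes k.\]
This is finite, since the $\mu$-invariant of $\Kc/K$ vanishes \cite{FW}. $\Box$

\section{Symbols of cyclotomic units}
From now on we assume Vandiver's conjecture for $p$. Put $\zeta=\zeta_p$ and $\oh=\z[\zeta,1/p]$. Let $\sigma_a$ be the automorphism raising $p$-power roots of unity to the $a$-th power. We write $K_2$ additively, and the tame symbol of $\{f,g\}$ at $v$ is the residue of $\pm g^{v(f)}/f^{v(g)}$. All $K_2$-groups, and the targets of all tame symbols, are tacitly tensored with $\z_{(p)}$. Thus roots of unity of order prime to $p$ may be ignored. We need three known results.

\begin{itemize}
\item[(A)] (\cite{Mi}, Lemma~2.2 and Theorem~2.3.) An element of $K_2(\q(z))$ with trivial tame symbols at all points of the affine line comes from $K_2(\q)$. At each such point $\xi$ there is a specialization homomorphism, which sends $\{f,g\}$ to $\{f(\xi),g(\xi)\}$ when $f$ and $g$ are units at $\xi$.

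\item[(B)] (\cite{Ta}, Theorem~6.2 and its proof.) The group $K_2(\oh)$ is the kernel in $K_2(K)$ of the tame symbols at the primes $\fl\nmid p$. There is a $\Delta$-isomorphism $\mu_p\otimes A(K)\simeq K_2(\oh)/p$. It sends $\sum\xi_\fl\otimes[\fl]$ to $p\alpha$, for any $\alpha\in K_2(K)$ whose tame symbols are the $\xi_\fl\in\mu_p$.

\item[(C)] (Tate; see \cite{MS}, Section~3.) There is a $\Delta$-isomorphism $K_2(\oh)/p\simeq H^2(K,\mu_p^{\otimes2})$ which takes symbols of units of $\oh$ to cup products of their Kummer classes.
\end{itemize}

For positive integers $a,c$ prime to $p$, and a prime $\ell\neq p$, define elements of $K_2(\q(z))$ by
\[[a,c]=\{1-z^a,1-z^c\},\qquad\theta_\ell=\Big\{\frac{1-z^\ell}{(1-z)^\ell},\,\ell\Big\}.\]
They specialize to zero at $z=0$. So by (A), a linear combination of them is determined by its tame symbols. Computations of this kind, in two variables, underlie the work of Sharifi and Venkatesh \cite{SV}.

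If $a$ and $c$ are coprime, the non-trivial tame symbols of $[a,c]$ are as follows: $1-\xi^c$ at the $\xi\neq1$ with $\xi^a=1$; $(1-\xi^a)^{-1}$ at the $\xi\neq1$ with $\xi^c=1$; and $c/a$ at $1$.

For $a\geq1$ prime to $p$, and any integer $c$ prime to $a$, we define $D(a,c)$ recursively. Set $D(1,c)=0$. If $a>1$, there is a $c'\equiv\pm c\pmod a$ with $0<c'<a$ and $p\nmid c'$, because the two candidates add up to $a$. Set
\begin{equation}\label{rec}
D(a,c)=[a,c']+D(c',a).
\end{equation}
By induction, $D(a,c)$ has tame symbol $1-\xi^c$ at the $\xi\neq1$ with $\xi^a=1$, tame symbol $1/a$ at $1$, and no others. In particular it does not depend on the choices made.

\begin{lem}
Let $v$ be a positive multiple of $\ell$ which is prime to $p$. Then
\[\theta_\ell=\sum_{j=0}^{\ell-1}D(\ell v,1+jv)-[\ell v,\ell]+[v,\ell]-\ell[v,1].\]
\end{lem}

\textbf{Proof}: We list the non-trivial tame symbols. For the sum over $j$ they are $1-\xi^\ell$ when $\xi^{\ell v}=1\neq\xi^v$, then $(1-\xi)^\ell$ when $\xi^v=1\neq\xi$, and $(\ell v)^{-\ell}$ at $1$. For
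\[[\ell v,\ell]-[v,\ell]=\Big\{\frac{1-z^{\ell v}}{1-z^v},\,1-z^\ell\Big\}\]
they are $1-\xi^\ell$ when $\xi^{\ell v}=1\neq\xi^v$, and $1/\ell$ when $\xi^\ell=1$. For $\ell[v,1]$ they are $(1-\xi)^\ell$ when $\xi^v=1\neq\xi$, and $v^{-\ell}$ at $1$. So the right side has tame symbol $\ell$ at the primitive $\ell$-th roots of unity, $\ell^{1-\ell}$ at $1$, and no others. The same is true of $\theta_\ell$. $\Box$

\medskip
Now fix a non-zero homomorphism $b:K_2(\oh)\rightarrow\fp$ with $b\circ\sigma_a=a^wb$ for all $a$. By (B), Vandiver's conjecture and Herbrand's theorem (\cite{Wa}, Proposition~6.16 and Theorem~6.17), we may take $w$ even with $4\leq w\leq p-3$. Lemma~2 shows that the specialization $\theta_\ell(\zeta)$ lies in $K_2(\oh)$. The following computation was suggested by Mazur's use of the winding element in \cite{Mz}.

\begin{lem}
There is a prime $\ell\equiv1\pmod p$ with $b(\theta_\ell(\zeta))\neq0$.
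\end{lem}

\textbf{Proof}: For $\ell\equiv1\pmod p$ we have $\theta_\ell(\zeta)=p\alpha$, where $\alpha=\frac{\ell-1}{p}\{\ell,1-\zeta\}$. The tame symbol of $\alpha$ at a prime $\fl\mid\ell$ is the $p$-th power residue symbol $\big(\frac{1-\zeta}{\fl}\big)$, and it is trivial at the other primes of $\oh$. Fix one $\fl\mid\ell$. Using (B) and summing over the primes $\sigma_a^{-1}\fl$, we obtain
\[b(\theta_\ell(\zeta))=b\Big(\Big(\frac{\eta}{\fl}\Big)\otimes[\fl]\Big),\qquad\eta=\prod_{a=1}^{p-1}(1-\zeta^a)^{a^{p-1-w}}.\]
By Vandiver's conjecture and \cite{Wa}, Theorem~8.2, the $1-\zeta^a$ with $1\leq a\leq(p-1)/2$ form a basis of $\oh^\times/\mu_p(\oh^\times)^p$. Since $w$ is even, $\eta$ is not a $p$-th power. Thus $\fl\mapsto\big(\frac\eta\fl\big)$ and $\fl\mapsto b(\zeta\otimes[\fl])$ are the values on Frobenius elements of two non-trivial characters of $\g_K$. No group is the union of two proper subgroups. So Chebotarev's theorem gives a prime $\fl\nmid p$ of degree one at which both values are non-trivial. $\Box$

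\medskip
For $u,v\in\fp^\times$ put $\phi(u,v)=b(\{1-\zeta^u,1-\zeta^v\})$. This function is antisymmetric and homogeneous of degree $w$. It is even in each variable, because $\{\zeta,1-\zeta^v\}=0$. Hence
\begin{equation}\label{expand}
\phi(u,v)=\sum_{i=0}^{p-2}\varepsilon_i\,u^iv^{w-i},
\end{equation}
where the set $S=\{i:\varepsilon_i\neq0\}$ consists of even numbers. By antisymmetry, $S$ is stable under $i\mapsto w-i$ modulo $p-1$. The Steinberg relation for $(1-\zeta^u)/(1-\zeta^{u+v})$ gives Manin's relation
\begin{equation}\label{manin}
\phi(u,v)=\phi(u,u+v)+\phi(u+v,v)\qquad(u+v\neq0),
\end{equation}
as observed by Busuioc \cite{Bu} and Sharifi \cite{Sh11}. This relation alone does not force $S$ to be large, since even period polynomials of small weight satisfy it. The next lemma excludes such solutions.

\begin{lem}
The set $S$ contains an element greater than $w$.
\end{lem}

\textbf{Proof}: Suppose not. Then the right side of \eqref{expand} is a homogeneous polynomial $P(u,v)$ of degree $w$, possibly zero, which is even in each variable. Antisymmetry and \eqref{manin} hold on at least $p-2>w$ lines through the origin, so they hold for $P$ identically.

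Consider the Farey graph. Its vertices are the primitive vectors of $\z^2$ up to sign, and two vertices are adjacent when they form a basis. For a linear form $x:\z^2\rightarrow\z$ and a path $\alpha=\alpha_0,\dots,\alpha_r=\beta$, put
\[\Pi_x(\alpha,\beta)=\sum_{i=0}^{r-1}P(x(\alpha_i),x(\alpha_{i+1})).\]
The graph becomes simply connected when its triangles $\{\alpha,\beta,\alpha+\beta\}$ are filled in. So the identities for $P$ show that this sum does not depend on the path.

Let $x$ be the second coordinate, and write $\infty=(1,0)$. We claim that whenever $cc^*\equiv\pm1\pmod a$,
\begin{equation}\label{path}
b(D(a,c)(\zeta))=\Pi_x((c^*,a),\infty)-P(1,0).
\end{equation}
For $a=1$ both sides vanish. For $a>1$, take $c'$ as in \eqref{rec} and choose $a^*$ with $c'c^*-aa^*=\pm1$. Then $(c^*,a)$ is adjacent to $(a^*,c')$, this edge contributes $P(a,c')$, and $aa^*\equiv\pm1\pmod{c'}$. So \eqref{path} follows by induction.

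Take $\ell$ as in Lemma~3, and $v=\ell m$ with $m>0$ prime to $p$. For $0<j<\ell$ let $\beta_j=(-j,\ell)$, and define $\tau_j\in SL_2(\z)$ by
\[\tau_j\alpha=\alpha+m\det(\alpha,\beta_j)\beta_j.\]
Then $\tau_j\beta_j=\beta_j$ and $\tau_j\infty=(1-jv,\ell v)$. Since $(1+jv)(1-jv)\equiv1\pmod{\ell v}$, equation \eqref{path} gives
\[b(D(\ell v,1+jv)(\zeta))=\Pi_{x\circ\tau_j}(\infty,\beta_j)-\Pi_x(\infty,\beta_j)-P(1,0).\]
The right side is a polynomial in $m$ of degree at most $w$, with constant term $-P(1,0)=P(0,1)$. For $j=0$ we have $D(\ell v,1)=[\ell v,1]$. Lemma~2 now shows that $b(\theta_\ell(\zeta))=Q(m)$ for all $m\in\fp^\times$, where $Q$ is a polynomial of degree at most $w$ with
\[Q(0)=\ell P(0,1)-P(0,\ell)+P(0,\ell)-\ell P(0,1)=0.\]
As $w<p-1$, the polynomial $Q$ is constant. Hence $b(\theta_\ell(\zeta))=0$, contradicting the choice of $\ell$. $\Box$

\begin{thm}
The set $S$ has more than $\sqrt{p/6}$ elements.
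\end{thm}

\textbf{Proof}: We use a finite difference form of the Wronskian method for counting zeros of sums with few terms (compare \cite{VP}). Put $\rho=|S|$ and
\[f(x)=\sum_i\varepsilon_ix^i,\qquad G(x)=f(1+x)=\sum_jG_jx^j.\]
Relation \eqref{manin} with $v=1$ reads $f(x)=G(x)-x^wG(1/x)$ for $x\neq0,-1$. Both sides vanish at $x=-1$, so this holds on all of $\fp^\times$. Let $(I,W)$ be either of the pairs
\[\big(\{0,\dots,w\},\,w\big),\qquad\big(\{w+1,\dots,p-2\},\,w+p-1\big).\]
Comparing coefficients gives $\varepsilon_j=G_j-G_{W-j}$ for $j\in I$.

For $i\in S$ put $a_i=p-1-i$, an even number between $2$ and $p-1$. Define polynomials of degree $a_i$ over $\fp$ by
\[H_i(Y)=\binom{Y+a_i}{a_i},\qquad H_i^*(Y)=H_i(W-Y).\]
For $0\leq j<p$ we have $\binom ij=(-1)^jH_i(j)$ in $\fp$. Since $W$ is even, it follows that
\begin{equation}\label{zeros}
\sum_{i\in S}\varepsilon_i\big(H_i(j)-H_i^*(j)\big)=0\qquad(j\in I\setminus S).
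\end{equation}
Expanding the products,
\[a_i!\,(H_i-H_i^*)=a_i(W-i)Y^{a_i-1}+\text{lower terms}.\]
The displayed coefficient vanishes only if $W=w=i$. In that case $H_i$ and $H_i^*$ have the same roots and are equal. Let $S'$ be $S$ with this index omitted if it occurs. Then \eqref{zeros} remains true with the sum taken over $S'$.

Let $\mathcal H$ be the family of the $N=2|S'|$ polynomials $H_i,H_i^*$ with $i\in S'$. Because the $a_i$ are even, its span has a basis with the $N$ distinct degrees $a_i,a_i-1$, all less than $p$. Consider
\[C(Y)=\det\big(H(Y+r)\big)_{H\in\mathcal H,\ 0\leq r<N}.\]
Pass to that basis, and replace the shifts by iterated forward differences. The coefficient of $Y^{\sum(2a_i-1)-\binom N2}$ is then a non-zero multiple of the Vandermonde determinant of the degrees, and there are no higher terms. So $C\neq0$, and this exponent is its degree.

Let $g_H$ be the greatest common divisor of the $H(Y+r)$, $0\leq r<N$. The roots of $H$ are $\deg H$ consecutive residues, so $\deg g_H\geq\deg H-(N-1)$. Hence
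\[C_0(Y)=\det\big(H(Y+r)/g_H(Y)\big)\]
is a non-zero polynomial, and
\[\deg C_0\leq N(N-1)-\binom N2-\frac N2\leq2\rho(\rho-1).\]

Suppose that $j,j+1,\dots,j+N-1$ all lie in $I\setminus S$. By \eqref{zeros}, the rows of the matrix defining $C_0(j)$ satisfy a linear relation with coefficients $\varepsilon_ig_{H_i}(j)$ and $-\varepsilon_ig_{H_i^*}(j)$. This relation is non-trivial. Indeed, let $i=\max S$. By Lemma~4 and the symmetry of $S$, we have $i\in S'$ and $i\geq(w+p-1)/2\geq W/2$. One of $\binom ij$ and $\binom i{W-j}$ is therefore non-zero, and so is one of $g_{H_i}(j)$ and $g_{H_i^*}(j)$. We conclude that $C_0(j)=0$.

There are at least $|I|-(N-1)-N|S\cap I|$ such $j$. As $N\leq2\rho$, this gives
\[|I|\leq2\rho^2-1+2\rho\,|S\cap I|.\]
Adding the inequalities for the two choices of $I$, we obtain $p-1\leq6\rho^2-2$. $\Box$

\medskip
\textit{Remark}: The weaker statement that $S$ is non-empty for every $b$ is the surjectivity conjectured in \cite{MS}, Conjecture~5.3. See \cite{Sh26} for its place in Sharifi's conjectures and for the work of Fukaya and Kato on them. None of that work is used here.

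\section{Cyclotomic Fields}
Under Vandiver's conjecture, each $\Delta$-eigenspace of $\varprojlim A(K_m)$ is a cyclic module over $\zp[[\G(\Kc/K)]]$, their sum is isomorphic to $\zp^{\lambda_p}$, and exactly $i_p$ of them are non-zero (\cite{Wa}, Theorem~10.16, and \cite{FW}). The group $A(K_n)$ is a quotient of this limit. Hence
\[e_n\leq s_n\leq\lambda_p,\]
and $e_n=1$, $s_n=i_p$ if either $n=1$ or $\lambda_p=i_p$.

In particular, the homomorphism $b$ of Section~3 is determined by $w$ up to a scalar. We write $b_w$, $\phi_w$, $\varepsilon_{w,i}$ and $S_w$ to show the dependence, and we read $i$ modulo $p-1$. Put $\rho_p=\min_w|S_w|$. Since $\rho_p>\sqrt{p/6}$ by Theorem~3, Theorem~1 is contained in the following statement.

\begin{thm}
Suppose $p$ satisfies Vandiver's conjecture. Then for every $n\geq1$ and every finite extension $F$ of $K_n$ in $\om$,
\[h(F)\geq1+\Big\lfloor\frac{\rho_p\,p^{n-1}}{e_ns_n}\Big\rfloor.\]
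\end{thm}

\textit{Remark 1}: The inertia group at $p$ is open in $\Gamma_n$. So the module $X$ of $K_n$ maps onto a subgroup of finite index in $\varprojlim A(K_m)$, which is infinite. This gives the upper bound $h(K_n)\leq d_n$ quoted in Section~1.

\textit{Remark 2}: For $p<1000$ with $i_p=1$ one has $\lambda_p=1$, and the values reported at the end of Section~4 of \cite{Sh08} give $\rho_p\geq\frac{p-1}2-6$. For these primes Theorem~4 gives $d_n-6p^{n-1}\leq h(K_n)\leq d_n$ for all $n$.

\medskip
The sets $S_w$ are not known to have an element in common. We therefore apply Lemma~1 to generic classes $t_\nu$, using the following observation.

\begin{lem}
Let $M$ be a matrix with $r$ rows whose entries are scalar multiples of indeterminates. Suppose that no indeterminate occurs twice in a row or twice in a column, and that each row has at least $r$ non-zero entries. Then $M$ has a non-zero $r\times r$ minor.
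\end{lem}

\textbf{Proof}: We use induction on $r$, the case $r=0$ being trivial. Let $y$ be an indeterminate occurring in $M$, say $r'$ times. Delete the $r'$ rows and $r'$ columns containing it. The remaining matrix satisfies the hypotheses, so it has a non-zero minor $\mu$ of size $r-r'$. Restoring the deleted rows and columns gives a minor of $M$ in which the coefficient of $y^{r'}$ is a non-zero multiple of $\mu$. $\Box$

\medskip
\textbf{Proof of Theorem 4}: Put $q=p^{n-1}$ and $U=(\z/p^n\z)^\times$. Let $L:U\rightarrow\z/q\z$ be the homomorphism with $L(1+p)=1$. The functions
\begin{equation}\label{basis}
v\mapsto v^{i'}\binom{L(v)}{m}\qquad(i'\in\z/(p-1)\z,\ \ 0\leq m<q)
\end{equation}
are well defined modulo $p$ by Lucas' theorem, and form a basis of the $\fp$-valued functions on $U$.

Let $B=\hm(H^2(K_n,\mu_p^{\otimes2}),\fp)$, a space of dimension $s_n$. By cyclicity, $\sigma_{1+p}$ acts on each non-zero $\Delta$-eigenspace of $B$ by a single Jordan block, of size at most $e_n\leq q$. Corestriction identifies $H^2(K,\mu_p^{\otimes2})$ with the coinvariants of $H^2(K_n,\mu_p^{\otimes2})$ under $\sigma_{1+p}$, because the cohomological dimension is 2. Using (C), we may thus choose a basis $b_{w,j}$ of $B$, with $j<e_n$, such that
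\[b_{w,0}=b_w\circ\operatorname{cor},\qquad b_{w,j}\circ\sigma_v=v^w\sum_{r\leq j}\binom{L(v)}{r}b_{w,j-r}.\]

For $i\in\z/(p-1)\z$ and $0\leq a<q$, set
\[t_{i,a}=\sum_{u\in U}u^{-i}\binom{L(u)}{a}x_n(u)\in V_n.\]
Replace $u$ by $uv$ and use $x_n(uv)\cup x_n(v)=\sigma_v(x_n(u)\cup x_n(1))$. This gives
\begin{multline}\label{cup}
b_{w,j}(t_{i,a}\cup x_n(v))\\
=v^{w-i}\sum_{r\leq j}\sum_{r'\leq a}\binom{L(v)}{r}\binom{L(v)}{r'}\,b_{w,j-r}(t_{i,a-r'}\cup x_n(1)).
\end{multline}
The class $t_{i,0}$ is the restriction of $\sum_{u\in\fp^\times}u^{-i}x_1(u)$, and $\operatorname{cor}x_n(1)=x_1(1)$. So by the projection formula,
\[b_{w,0}(t_{i,0}\cup x_n(1))=\sum_{u\in\fp^\times}u^{-i}\phi_w(u,1)=-\varepsilon_{w,i}.\]
Moreover $\binom Yr\binom Y{r'}-\binom{r+r'}r\binom Y{r+r'}$ is an integral combination of the $\binom Ym$ with $m<r+r'$. Expand \eqref{cup} in the basis \eqref{basis}. Only $i'=w-i$ occurs. The coefficient of index $m$ is zero if $m>a+j$, and equals $-\varepsilon_{w,i}\binom mj$ if $m=a+j$.

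Now put $c=\lfloor\rho_pq/(e_ns_n)\rfloor$. With indeterminates $y_{\nu,i,a}$, set
\[t_\nu=\sum_{i,a}y_{\nu,i,a}\,t_{i,a}\qquad(1\leq\nu\leq c).\]
Let $M$ be the matrix expressing the $cs_n$ functions $v\mapsto b_{w,j}(t_\nu\cup x_n(v))$ in the basis \eqref{basis}. Give $y_{\nu,i,a}$ the weight $a$. By the previous paragraph, the entry of $M$ in row $(\nu,w,j)$ and column $(i',m)$ involves only terms of weight at least $m-j$. Its part of weight $m-j$ is
\[-\varepsilon_{w,w-i'}\binom mj\,y_{\nu,\,w-i',\,m-j},\]
to be read as zero if $m<j$. Let $M_0$ be the matrix of these parts. Each minor of $M_0$ is a homogeneous component of the corresponding minor of $M$.

We check that Lemma~5 applies to $M_0$. The indeterminate $y_{\nu,i,a}$ can occur only in a row $(\nu,w,j)$, and there only in column $(w-i,a+j)$. This row and this column determine each other. Next write $j=\sum_{\kappa=0}^{n-2}j_\kappa p^\kappa$ in base $p$. By Lucas' theorem, the number of $m<q$ with $\binom mj\neq0$ in $\fp$ is
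\[\prod_\kappa(p-j_\kappa)\geq\prod_\kappa\frac p{j_\kappa+1}\geq\frac q{j+1}\geq\frac q{e_n}.\]
So each row of $M_0$ has at least $\rho_pq/e_n\geq cs_n$ non-zero entries.

Hence $M_0$, and with it $M$, has a non-zero minor of size $cs_n$. Specialize the indeterminates in a finite field $k$ so that this minor of $M$ stays non-zero. The linear forms $x\mapsto b_{w,j}(t_\nu\cup x)$ on $V_n\otimes k$ are then independent, which is the hypothesis of Lemma~1. That lemma and Theorem~2 give $h(F)\geq c+1$. $\Box$

\medskip
\textbf{Proof of Corollary 1}: It suffices that the strict lower bound in Theorem~1 be at least 1. In case (1) take $n=1$, so that $e_1s_1=i_p$. In case (2) take $n=2$, so that $e_2s_2=i_p<p/2$. Case (3) is immediate.

For $p<2^{31}$, Vandiver's conjecture holds and $i_p\leq9$, by \cite{HHO}. This gives (1) when $p\geq486$. The smaller irregular primes satisfy $p\geq37$ and $i_p\leq2$ (see the tables in \cite{Wa}), so (1) holds for them too. $\Box$

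\end{document}
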